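\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}_{\kappa}}
\newcommand{\om}{\omega}
\newcommand{\te}{\theta}
\newcommand{\bb}{\beta}
\newcommand{\ee}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\Vol}{\operatorname{Vol}}
\DeclareMathOperator*{\ls}{lim\,sup^{*}}

\begin{document}

\title{Invariance of Plurigenera in K\"ahler families}
\author{Claude}
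\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi:\X\to\Delta$ be a smooth proper family whose total space is K\"ahler. We show that every pluricanonical form on a fiber extends to $\X$, so that the plurigenera of the fibers are constant. This proves Siu's conjecture for K\"ahler families in all dimensions. We also show that the volumes of adjoint classes are constant in such a family. The main tool is a Wronskian for quasi-plurisubharmonic functions in transcendental classes. We construct it on resolutions of analytic singularities and extend it by approximation.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec: intro}

The plurigenera $P_m(X)=h^0(X,mK_X)$ are the basic bimeromorphic invariants of a compact complex manifold, and it is an old problem to decide when they are preserved by deformation. For K\"ahler manifolds, Hodge theory answers this for $m=1$. In \cite{Lev83}, Levine applied Hodge theory on cyclic covers to extend pluricanonical forms whose zero divisor is smooth.

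In \cite{Siu98}, Siu proved invariance of plurigenera for projective families of general type, and in \cite{Siu02} he removed the general type assumption and conjectured the K\"ahler analog. In \cite{Pau07}, P\u{a}un found a short proof of the projective case. These proofs apply the Ohsawa--Takegoshi theorem inductively to the bundles $kK+A$, where $A$ is ample. A K\"ahler family need not carry such a bundle.

In \cite{CP20}, Cao--P\u{a}un extended pluricanonical forms to infinitesimal neighborhoods of a fiber of a K\"ahler family under additional hypotheses. Using the minimal model program, Hacon--Li--Rao \cite{HLR26} treated families of K\"ahler threefolds. In arbitrary dimension, Li--Liu--Rao \cite{LLR26} showed that nefness of the canonical bundle is preserved in smooth K\"ahler families.

By a \emph{K\"ahler family} we mean a proper holomorphic submersion $\pi:\X\to\Delta$ from a K\"ahler manifold to the unit disc, with connected fibers $X_t=\pi^{-1}(t)$. We prove the conjecture for these families, with no assumption on the dimension or on the canonical bundle.

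\begin{thm}\label{thm: main}
Let $\pi:\X\to\Delta$ be a K\"ahler family, let $m\geq1$, and let $L$ be a line bundle on $\X$ with a smooth metric of semipositive curvature. Then the restriction map
\[
H^0(\X,mK_{\X}+L)\to H^0(X_t,mK_{X_t}+L)
\]
is surjective for every $t$, and $h^0(X_t,mK_{X_t}+L)$ does not depend on $t$. In particular, the plurigenera and the Kodaira dimension of $X_t$ are constant.
\end{thm}

The conjecture is also stated in the literature assuming only that each fiber is K\"ahler. Our proof uses a K\"ahler form on the total space, and it does not cover that more general statement.

\subsection{Volumes of adjoint classes}
In the projective case, invariance of twisted plurigenera implies that the volume of $K_{X_t}+A$ is constant. A transcendental class has no sections to count, so the corresponding statement is a separate problem. It was studied in \cite{HLR26} for threefolds and for families with a projective central fiber. We solve it on the way to Theorem~\ref{thm: main}.

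\begin{thm}\label{thm: volume}
Let $\pi:\X\to\Delta$ be a K\"ahler family and let $\alpha$ be a smooth closed semipositive $(1,1)$-form on $\X$. Then $\Vol\big(c_1(K_{X_t})+\{\alpha|_{X_t}\}\big)$ does not depend on $t$.
\end{thm}

\subsection{Strategy of the proof}
To extend $s\in H^0(X_0,mK_{X_0})$, it is enough to find a positively curved singular metric on $K_{\X}$ whose restriction to $X_0$ is not much more singular than $\frac1m\log|s|^2$. We obtain it as a limit of potentials in the classes $c_1(K_{\X})+\ee\{\om\}$, where $\om$ is a K\"ahler form.

The inductive use of the Ohsawa--Takegoshi theorem is replaced by an operation modeled on the classical Wronskian. Let the fibers have dimension $n$, put $N=\binom{n+k}{n}$, and take $N$ sections of a line bundle $F$ on $\X$. The determinant of their $k$-jets along the fibers is a section of $N(F+\frac{k}{n+1}K_{\X})$. If the sections have a common factor on $X_0$, this factor comes out of the determinant. So the Wronskian moves a class in the direction of $K_{\X}$ and keeps track of the singularities on $X_0$.

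In Section~\ref{sec: Kahler} we define an analog for a K\"ahler form, with the Monge--Amp\`ere energy playing the role of the logarithm of a determinant, as in Berman--Boucksom \cite{BB10}. It is plurisubharmonic by a minimum principle in the spirit of Kiselman \cite{Kis78}. To pass from K\"ahler forms to singular potentials, we use the idea with which Gupta \cite{G24} built the $d_p$ metrics in big classes: approximate by potentials with analytic singularities, resolve them, subtract the divisor, work in the remaining class, and take a limit. The outcome is a potential $\W\vp$ in the class $\{\te\}+\ka c_1(K_{\X})$, attached to any $\te$-psh function $\vp$ on $\X$, which behaves like
\[
\vp+\ka\log\frac{(\te+dd^c\vp)^n}{\om^n}.
\]

Iterating $\W$ gives a discrete substitute for the K\"ahler--Ricci flow of the fibers. Plurisubharmonic variation of canonical metrics is due to Tsuji \cite{Tsu10} and Schumacher \cite{Sch12}, and to P\u{a}un \cite{Pau17} for adjoint classes that are K\"ahler on the fibers. Our classes are only big, and every iterate is plurisubharmonic on $\X$ by construction. We bound the iterates from below on $X_0$ and from above on every fiber. The barriers for both bounds come from Gupta's approximation scheme again. Each bound equals the logarithm of a volume up to a uniform constant. By Theorem~\ref{thm: volume} the two volumes agree, so we can normalize and let $\ee\to0$.

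\subsection{Organization}
Section~\ref{sec: prelim} collects the results that we quote. Section~\ref{sec: Kahler} defines the Wronskian of a K\"ahler form, and Section~\ref{sec: general} extends it to arbitrary potentials. Section~\ref{sec: barriers} constructs the barriers. In Section~\ref{sec: iteration} we run the iteration and prove Theorem~\ref{thm: volume}. Theorem~\ref{thm: main} is proved in Section~\ref{sec: plurigenera}.

\section{Preliminaries}\label{sec: prelim}

We fix a K\"ahler family with fibers of dimension $n\geq1$, and a K\"ahler form $\om$ on $\X$ with $\int_{X_t}\om^n=1$. It suffices to prove our theorems over smaller discs (see the end of Section~\ref{sec: plurigenera}). We therefore assume that the family and all smooth data are defined over a neighborhood of $\overline\Delta$. The letter $C_n$ denotes a positive constant that depends only on $n$ and may change from line to line.

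\subsection{Quasi-plurisubharmonic functions}
We use $dd^c=\frac{i}{2\pi}\partial\bar\partial$, so that $(dd^c\log|z|^2)^n=\delta_0$ on $\C^n$. For a smooth closed real $(1,1)$-form $\te$ we write $\te_u=\te+dd^cu$. The set of $\te$-psh functions on $M$ that are not identically $-\infty$ is $\PSH(M,\te)$. We refer to \cite{GZ17} for standard facts of pluripotential theory.

Suppose that $u_k$ is $(\te+\delta_k\om)$-psh or identically $-\infty$, that $\delta_k\to0$, and that the $u_k$ are locally uniformly bounded above. Then
\[
\ls_{k}u_k:=\lim_{l\to\infty}\Big(\sup_{k\geq l}u_k\Big)^*
\]
is $\te$-psh or identically $-\infty$. It is at least $\limsup_k u_k$ everywhere, with equality almost everywhere. We also use that if $u$ is quasi-psh, $f$ is upper semicontinuous, and $u\leq f$ almost everywhere, then $u\leq f$ everywhere.

A \emph{fibered chart} is a system of coordinates $(t,z)$ with $t=\pi$. In such a chart we put
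\[
J=\frac{\om^n|_{X_t}}{(dd^c|z|^2)^n},\qquad \chi=dd^c\log J .
\]
The form $\chi$ is globally defined and represents $c_1(K_{\X})$, where we identify $K_{\X}$ with $K_{\X/\Delta}$ by means of $dt$. The unit ball of $\C^n$ is denoted by $\B$.

\subsection{Volumes}\label{subsec: volumes}
Let $X$ be compact K\"ahler. The \emph{mass} of $u\in\PSH(X,\te)$ is the integral of the non-pluripolar product $\te_u^n$. If $\{\te\}$ is big, then $\Vol(\te)>0$ is the mass of $V_\te=\sup\{u\in\PSH(X,\te):u\leq0\}$. Otherwise $\Vol(\te)=0$. We need the following facts.

\begin{enumerate}
\item[(V1)] If $u,v\in\PSH(X,\te)$ are locally bounded outside a proper analytic subset and $u\leq v+O(1)$, then the mass of $u$ is at most that of $v$ \cite[Theorem 1.16]{BEGZ10}.
\item[(V2)] The volume is continuous on $H^{1,1}(X,\R)$ \cite[Section 4]{Bou02}.
\item[(V3)] For a smooth closed real $(1,1)$-form $\te$ on $\X$, the function $t\mapsto\Vol(\te|_{X_t})$ is upper semicontinuous \cite[Section 4]{Bou02}.
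\end{enumerate}

\subsection{Modifications}
\begin{mydef}
We say that $\vp\in\PSH(M,\te)$ has a \emph{K\"ahler model} if $Z(\vp):=\{\vp=-\infty\}$ is analytic and there is a modification $\mu:Y\to M$, with $Y$ smooth and $\mu$ an isomorphism over $M\setminus Z(\vp)$, such that
\[
\mu^*\te_\vp=\bb+[E].
\]
Here $\bb$ is a K\"ahler form and $E$ is an effective $\R$-divisor.
\end{mydef}

We identify functions on $M\setminus Z(\vp)$ with their pullbacks to $Y$. If $M$ is compact, the mass of $\vp$ is $\int_Y\bb^n$. In that case $u\mapsto\vp+u$ is a bijection from $\PSH(Y,\bb)$ to the set of $\te$-psh functions that are at most $\vp+O(1)$; compare \cite[Theorem 3.1]{G24}.

\begin{lem}\label{lem: regularization}
Let $(M,\om)$ be K\"ahler, and let $M'$ be a relatively compact domain in $M$ (possibly $M'=M$). Let $\vp\in\PSH(M,\te)$, let $f>\vp$ be continuous, and let $\delta>0$. There are functions $\vp'$ and $\rho$ on $M'$ such that:
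\begin{enumerate}
\item $\vp\leq\vp'\leq f$;
\item $\rho\leq0$ is $\delta\om$-psh and smooth outside $\{\vp'=-\infty\}$;
\item for every $\eta\in(0,1]$, the function $\vp'+\eta\rho$ is $(\te+\delta\om)$-psh and has a K\"ahler model.
\end{enumerate}
If $\vp\not\equiv-\infty$ on a connected compact smooth hypersurface of $M'$, we may assume that the strict transform of this hypersurface is smooth.
\end{lem}

\begin{proof}
We use Demailly's regularization theorem \cite{Dem92} in the form of \cite[Theorem 3.2]{DP04}. Its construction uses a finite cover by balls, so it applies near $\overline{M'}$. It gives a $(\te+\frac\delta2\om)$-psh function $\vp'$ satisfying (1), and a composition $\mu$ of blowups with smooth centers over $\{\vp'=-\infty\}$, such that $\mu^*(\te+\frac\delta2\om)_{\vp'}$ is the sum of a smooth semipositive form and an effective divisor. Further blowups over the same set make the strict transform of the hypersurface smooth.

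There is an effective exceptional $\R$-divisor $F$, with a smooth metric of curvature $R_F$, such that $\frac\delta2\mu^*\om-R_F$ is K\"ahler over $M'$. Let $\rho\leq0$ satisfy $dd^c(\rho\circ\mu)=[F]-R_F$. Since $\frac\delta2\mu^*\om-\eta R_F$ is K\"ahler for all $\eta\in(0,1]$, we get (2) and (3).
\end{proof}

\subsection{Monge--Amp\`ere energy}
Let $(Y,\bb)$ be compact K\"ahler of dimension $n$. The energy of a bounded $\bb$-psh function $u$ is
\[
I(u)=\frac1{n+1}\sum_{j=0}^n\int_Yu\,\bb_u^j\wedge\bb^{n-j}.
\]
It is concave, it is continuous along decreasing sequences, and it satisfies
\begin{equation}\label{eq: energy}
\int_Y(u-v)\bb_u^n\leq I(u)-I(v)\leq\int_Y(u-v)\bb_v^n .
\end{equation}
For continuous $f$, let $P_\bb(f)$ be the largest $\bb$-psh function below $f$. Its Monge--Amp\`ere measure is carried by $\{P_\bb(f)=f\}$. The next formula is a version of the layer-cake computations with rooftop envelopes in \cite[Section 2.5]{G24}.

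\begin{lem}\label{lem: layer cake}
Let $f\leq0$ be continuous. For $y\geq0$ put $P_y=P_\bb(\min(f+y,0))$ and $N(y)=\bb_{P_y}^n(\{P_y<0\})$. Then
\[
-I(P_\bb(f))=\int_0^\infty N(y)\,dy .
\]
\end{lem}

\begin{proof}
Let $y<y'$. We have $0\leq P_{y'}-P_y\leq y'-y$, and this difference vanishes on $\{P_y=0\}$. At $\bb^n_{P_{y'}}$-almost every point of $\{P_{y'}<0\}$ we have $P_{y'}=f+y'$, so the difference equals $y'-y$ there. By \eqref{eq: energy},
\[
(y'-y)N(y')\leq I(P_{y'})-I(P_y)\leq(y'-y)N(y).
\]
Thus $N$ is nonincreasing. Since $P_y=0$ for large $y$, the formula follows by taking Riemann sums.
\end{proof}

\subsection{Existence and extension results}
Besides the theorems of Aubin and Yau \cite{Aub78,Yau78}, we use the following two results.

\begin{thm}[{\cite[Theorem 1.1]{GL10}}]\label{thm: Dirichlet}
Let $(M,\bb)$ be a compact K\"ahler manifold of dimension $d$ with nonempty smooth boundary. Suppose $\underline U\in C^\infty(M)$ satisfies $\bb_{\underline U}>0$ and $\bb_{\underline U}^d\geq\bb^d$. Then there is $U\in C^\infty(M)$ with $\bb_U>0$, $\bb_U^d=\bb^d$, and $U=\underline U$ on $\partial M$.
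\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{Cao17}}]\label{thm: OT}
Let $F$ be a line bundle on the total space of a K\"ahler family. Let $h$ be a singular metric on $F$ with positive curvature current, such that $h|_{X_0}\not\equiv+\infty$. Then every section of $K_{X_0}+F$ that is $L^2$ with respect to $h|_{X_0}$ extends to a section of $K_{\X}+F$.
\end{thm}

The last lemma is a standard gluing; compare \cite[Proposition 2.1]{CGZ13}.

\begin{lem}\label{lem: hypersurface}
Let $S$ be a compact smooth hypersurface in a K\"ahler manifold $(M,\bb)$, and let $M'$ be a relatively compact open neighborhood of $S$. If $u\in C^\infty(S)$ is negative and $\bb|_S+dd^cu>0$, then $u$ extends to a continuous $\bb$-psh function $\tilde u\leq0$ on $M'$.
\end{lem}

\begin{proof}
Let $s_S$ be the canonical section of $\mathcal O(S)$, with a metric such that $|s_S|<1$ on $\overline{M'}$. Extend $u$ smoothly and add a large multiple of $|s_S|^2$. The resulting function $u_1$ is negative and $\bb$-psh near the closure of some neighborhood $O\Subset M'$ of $S$. For small $\delta>0$, the function $\delta\log|s_S|^2$ is $\bb$-psh on $M'$ and exceeds $u_1$ near $\partial O$. Take $\tilde u=\max(u_1,\delta\log|s_S|^2)$ on $O$, and $\tilde u=\delta\log|s_S|^2$ elsewhere.
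\end{proof}

\section{The Wronskian of a K\"ahler form}\label{sec: Kahler}

In this section $(Y,\bb)$ is a K\"ahler manifold with a proper submersion onto an open subset of $\C$. The fibers $Y_t$ are connected of dimension $n$. We fix $\ka>0$ and put
\[
\tau=(n+1)\ka .
\]
We work in a fibered chart on which $\bb=dd^c\Phi$. For a compact subset $K$ of the chart that lies in one fiber $Y_t$, define
\begin{equation}\label{eq: D}
\D(K)=\inf_u\Big\{\sup_K(\Phi+u)-\tau^{-n}I(u)\Big\}\in[-\infty,\infty).
\end{equation}
The infimum is over bounded $u\in\PSH(Y_t,\bb)$ with $u\leq0$, and $I$ is the energy on $(Y_t,\bb)$. The expression in braces is convex in $u$, and $\D(K)$ increases with $K$.

Every $\bb$-psh function on $Y_t$ is a decreasing limit of smooth ones \cite{BK07}. After scaling and subtracting small constants, we see that the infimum is unchanged if we only allow smooth $u<0$ with $\bb_u>0$ on $Y_t$. We call such functions \emph{admissible}.

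For $x=(t,z)$ and $A\in GL_n(\C)$, let $K(x,A)=\{(t,z+A\zeta):\zeta\in\overline\B\}$. We define
\[
F_A(x)=\D(K(x,A))-\ka\log|\det A|^2,\qquad W(x)=\sup_{A}\limsup_{r\to0}F_{rA}(x).
\]
The function $F_A$ is defined on the open set where $K(x,A)$ lies in the chart.

\begin{thm}\label{thm: psh}
On each component of its domain, $F_A$ is plurisubharmonic or identically $-\infty$.
\end{thm}

\begin{proof}
A smooth extension of an admissible function is admissible on nearby fibers, and the expression in \eqref{eq: D} then varies continuously with $x$. Hence $F_A$ is upper semicontinuous.

Let $w\mapsto x(w)=(t(w),z(w))$ be an affine disc that maps $\{|w|\leq1\}$ into the domain of $F_A$. Let $f$ be a continuous function on the unit circle with $f(w)>\D(K(x(w),A))$. We must show that $\D(K(x(0),A))$ is at most the mean of $f$.

Let $M$ be the pullback of the family $Y$ to the closed unit disc by $t(w)$. For $\eta>0$, the form $\bb'=\bb+\eta\,dd^c|w|^2$ is K\"ahler on $M$, and it agrees with $\bb$ on the fibers. For $u\in C^\infty(M)$ write $u_w$ for the restriction to the fiber over $w$, and put
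\[
H_u(w)=\sup_{K(x(w),A)}(\Phi+u_w)-\tau^{-n}I(u_w).
\]
We can cover the unit circle by finitely many open sets $O_i\subset\C$ and choose $u^i\in C^\infty(M)$ such that $u^i_w$ is admissible for $w\in O_i$, and $H_{u^i}<f$ on the part of the circle in $O_i$. Take $\xi_i\in C_c^\infty(O_i)$ with $\xi_i\geq0$, $\sum\xi_i\leq1$, and $\sum\xi_i=1$ on the circle. Put $u=\sum\xi_i(w)u^i$. Then $\bb_u>0$ on every fiber, and by convexity $H_u<f$ on the circle.

For large $C$, the function $u+C(|w|^2-1)$ is a subsolution as in Theorem~\ref{thm: Dirichlet}. So there is a smooth $U$ with
\[
\bb'_U>0,\qquad(\bb'_U)^{n+1}=(\bb')^{n+1},\qquad U=u\ \text{ on }\partial M .
\]
The equation reads $dd^cU\wedge\sum_j(\bb'_U)^j\wedge(\bb')^{n-j}=0$. It has two consequences. First, $U\leq0$ by the maximum principle, so $U_0$ is a competitor in \eqref{eq: D}. Second, $w\mapsto I(U_w)$ is harmonic, because $dd^c$ commutes with integration along the fibers.

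For each $\zeta\in\overline\B$, the map $w\mapsto(t(w),z(w)+A\zeta)$ is a holomorphic section of $M$, and $\Phi+\eta|w|^2+U$ is subharmonic along it. Taking the supremum over $\zeta$, we find that the continuous function $H_U(w)+\eta|w|^2$ is subharmonic. Therefore
\[
\D(K(x(0),A))\leq H_U(0)\leq\frac1{2\pi}\int_0^{2\pi}f(e^{iy})\,dy+\eta .
\]
Let $\eta\to0$.
\end{proof}

The next lemma plays the role of the Cauchy estimates. We allow an analytic set to be missing from the chart, since later the chart will live on the target of a modification.

\begin{lem}\label{lem: upper}
Let $x=(t,0)$. Suppose that the chart contains $\{t\}\times(\B\setminus Z)$, where $Z\subset\B$ is an analytic set with $0\notin Z$, and that $\Phi\leq M$ there for a constant $M$. Then
\[
W(x)\leq M+n\ka\log(4n).
\]
\end{lem}

\begin{proof}
Fix $A$, with singular values $a_1,\dots,a_n$. After a unitary change of $z$, the set $K=K(x,rA)$ lies in the interior of the polydisc $K'=\{|z_i|\leq2ra_i\}$. Let $\Omega=\{|z_i|<n^{-1/2}\}\subset\B$, and for small $r$ put
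\[
\ell_i=-\log(4nr^2a_i^2),\qquad\ell=(\ell_1\cdots\ell_n)^{1/n}.
\]
The relative extremal function of $K'$ in $\Omega$ is $\max(-1,\max_i\ell_i^{-1}\log(n|z_i|^2))$. Hence the Bedford--Taylor capacity of $K'$ in $\Omega$ is $\ell^{-n}$.

Given $\delta>0$, take $r$ so small that $K'\cap Z=\emptyset$ and $|\Phi-\Phi(x)|<\delta$ on $K'$. Put $b=M-\Phi(x)+\delta$ and $R=\tau\ell-b$, which is positive for small $r$. Choose a continuous $f:Y_t\to[-R,0]$ that equals $-R$ on $K$ and vanishes outside $K'$. We apply Lemma~\ref{lem: layer cake} to $f$.

For $y\geq R$ we have $N(y)=0$. For $y<R$ we have $y-R\leq P_y\leq0$, and $N(y)\leq\bb^n_{P_y}(K')$. The function $\Phi+P_y$ extends across $Z$ to a psh function on $\B$. It is at most $M$ on $\B$, and at least $M-(b+R-y)$ near $K'$. Replacing it by its maximum with the latter constant, the definition of capacity gives $N(y)\leq(b+R-y)^n\ell^{-n}$. Therefore
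\[
-I(P_\bb(f))\leq\frac{(b+R)^{n+1}}{(n+1)\ell^n}=\frac{\tau^{n+1}\ell}{n+1}.
\]
Using $P_\bb(f)$ as a competitor in \eqref{eq: D}, we obtain
\[
\D(K)\leq\Phi(x)+\delta-R+\frac{\tau\ell}{n+1}=M+2\delta-n\ka\ell .
\]
The $\ell_i$ tend to infinity and their differences are constant. Hence, as $r\to0$,
\[
n\ell=\sum_i\ell_i+o(1)=-\log|\det(rA)|^2-n\log(4n)+o(1).
\]
This proves the lemma.
\end{proof}

\begin{lem}\label{lem: lower}
Let $x=(t,0)$ and $\sigma\geq\tau$. Suppose that $v\in\PSH(Y_t,\bb)$ satisfies $v\leq0$, and that $\Phi+v=\sigma\log|z|^2+c$ near $x$ for a constant $c$. Then
\[
W(x)\geq\Big(1-\frac{n\ka}{\sigma}\Big)\Phi(x)+\frac{n\ka}{\sigma}\,c .
\]
\end{lem}

\begin{proof}
Subtracting a constant from $\Phi$, we may assume $\Phi(x)=0$. Given $\delta>0$, let $r$ be small enough that $|\Phi|<\delta$ on $K=\{t\}\times r\overline\B$ and that
\[
L:=-\frac\tau\sigma\big(\sigma\log r^2+c-\delta\big)>0.
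\]
Put $v'=\max(\frac\tau\sigma v,-L)$. The function $\max(v,-\frac\sigma\tau L)$ equals $v$ near $\partial K$, so by Stokes' theorem its Monge--Amp\`ere mass on $K$ is $\sigma^n$. Thus
\[
-L\leq v'\leq0,\qquad\bb_{v'}^n(K)\geq\tau^n .
\]

Let $u$ be admissible, put $R=-\sup_Ku$, and apply Lemma~\ref{lem: layer cake} with $f=u$. Let $0\leq y<R$ and $0<b<\min(1,(R-y)/L)$. Since $P_y\leq y-R$ on $K$, we have $K\subset\{P_y<bv'\}\subset\{P_y<0\}$. The comparison principle gives
\[
N(y)\geq\int_{\{P_y<bv'\}}\bb^n_{P_y}\geq\int_{\{P_y<bv'\}}\bb^n_{bv'}\geq b^n\tau^n .
\]
It follows that
\[
-\tau^{-n}I(u)\geq\int_0^R\min(1,y/L)^n\,dy\geq R-\frac{nL}{n+1}.
\]
Also $\sup_K(\Phi+u)\geq-R-\delta$. Hence
\[
\D(K)\geq-\delta-\frac{nL}{n+1}=\ka\log r^{2n}+\frac{n\ka}{\sigma}(c-\delta)-\delta .
\]
Let $r\to0$ and then $\delta\to0$.
\end{proof}

The canonical bundle enters through the way $W$ depends on the chart.

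\begin{lem}\label{lem: transformation}
The upper semicontinuous regularization $W^*$ is plurisubharmonic or identically $-\infty$, and $W^*=W$ almost everywhere. Adding a pluriharmonic function to $\Phi$ adds the same function to $W^*$. Changing the fibered chart from $(t,z)$ to $(t,z')$ replaces $W^*$ by $W^*-\ka\log|\det(\partial z'/\partial z)|^2$.
\end{lem}

\begin{proof}
If we add a pluriharmonic function to $\Phi$, then $F_{rA}(x)$ changes by its value at $x$, up to $o(1)$. Let $T=(\partial z'/\partial z)(x)$. For $\delta>0$ and small $r$, the ellipsoid with matrix $rTA$ in the new chart lies between $K(x,(1-\delta)rA)$ and $K(x,(1+\delta)rA)$. Since $\D$ is monotone, $W$ obeys both transformation rules pointwise.

For fixed $A$, the proof of Lemma~\ref{lem: upper}, applied on small coordinate balls, bounds $F_{rA}$ from above locally uniformly in $x$ as $r\to0$. By Theorem~\ref{thm: psh}, the function $W_A=\lim_{\delta\to0}(\sup_{r<\delta}F_{rA})^*$ is psh or identically $-\infty$. It dominates $\limsup_rF_{rA}$, with equality almost everywhere. So Lemma~\ref{lem: upper} bounds $W_A$ from above locally, uniformly in $A$.

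By Choquet's lemma, the psh function $(\sup_AW_A)^*$ agrees almost everywhere with a supremum over countably many $A$. Thus it equals $W$ almost everywhere and dominates $W$ everywhere, and hence it is $W^*$.
\end{proof}

\section{From K\"ahler models to arbitrary potentials}\label{sec: general}

We return to the family $\X$. The goal of this section is the following statement.

\begin{thm}\label{thm: Wronskian}
Let $\te$ be a smooth closed real $(1,1)$-form on $\X$, let $\vp\in\PSH(\X,\te)$ satisfy $\vp|_{X_0}\not\equiv-\infty$, and let $\ka>0$. There is a function $\W\vp$, which is $(\te+\ka\chi)$-psh or identically $-\infty$, with the following properties.
\begin{enumerate}
\item[(a)] Let $x=(t,0)$ in a fibered chart that contains $\{t\}\times\overline\B$ and on which $\te=dd^cp$. Then
\[
\W\vp(x)\leq\sup_{\{t\}\times\overline\B}(\vp+p)-p(x)+\ka\log\frac{\ka^n}{J(x)}+C_n\ka .
\]
\item[(b)] Let $\te|_{X_0}=\te'+\te''$, with $\te',\te''$ smooth and closed. Let $g\in\PSH(X_0,\te')$ have a K\"ahler model and satisfy $(\te'_g)^n\geq c\,\om^n$ outside $Z(g)$, for a constant $c>0$. Let $\psi\in\PSH(X_0,\te'')$ be finite and continuous outside a proper analytic subset. If $\vp\geq g+\psi$ on $X_0$ and $\ka\leq\ka_0(\te',g)$, then
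\[
\W\vp\geq g+\psi+\ka\log c-C_n\ka\qquad\text{on }X_0 .
\]
The constant $\ka_0(\te',g)>0$ depends only on $\te'$ and $g$.
\end{enumerate}
\end{thm}

\subsection{Potentials with a K\"ahler model}
Suppose first that $\vp$ has a K\"ahler model $\mu:Y\to\pi^{-1}(\Delta')$, $\mu^*\te_\vp=\bb+[E]$, over a disc $\Delta'\ni0$. Put $Z=Z(\vp)$. There is a discrete set $\Sigma\subset\Delta'$ such that $\pi\circ\mu$ is a submersion over $\Delta'\setminus\Sigma$, and $X_t\not\subset Z$ for $t\notin\Sigma$. We apply Section~\ref{sec: Kahler} to $(Y,\bb)$ over $\Delta'\setminus\Sigma$.

Away from $Z\cup\pi^{-1}(\Sigma)$, a fibered chart of $\X$ is also a fibered chart of $Y$, and $\Phi=\vp+p$ is a potential for $\bb$. Define
\begin{equation}\label{eq: definition}
\W\vp=W^*-p+\ka\log\frac{\ka^n}{J}.
\end{equation}
By Lemma~\ref{lem: transformation}, this does not depend on the chart or on $p$, and it is $(\te+\ka\chi)$-psh or identically $-\infty$.

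Take a chart as in (a) and translate the ball to nearby centers $x'$. By Lemma~\ref{lem: upper}, the inequality in (a) holds at almost every $x'$. Its right hand side is upper semicontinuous in $x'$. Hence $\W\vp$ is locally bounded above near $Z\cup\pi^{-1}(\Sigma)$, it extends across this analytic set, and (a) holds at every point of $\pi^{-1}(\Delta')$.

The fiber of $Y$ over $0$ may be singular, so the lower bound on $X_0$ has to come from nearby fibers.

\begin{lem}\label{lem: central fiber}
In this situation, suppose that $X_0\not\subset Z$ and that the strict transform $S$ of $X_0$ is smooth. Let $x=(0,0)\in X_0\setminus Z$ in a fibered chart. Suppose that $v\in\PSH(X_0,\te)$ satisfies $v\leq\vp$, and that $v=2\tau\log|z|^2+q$ near $x$ with $q$ continuous. Then
\[
\W\vp(x)\geq\Big(1-\frac{n\ka}{2\tau}\Big)\vp(x)+\frac{n\ka}{2\tau}\,q(x)+\ka\log\frac{\ka^n}{J(x)} .
\]
\end{lem}

\begin{proof}
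Choose $p$ with $p(x)=0$. The function $u=v-\vp\leq0$ extends to a $\bb$-psh function on $S$. Near $x$ in $S$ we have $\Phi+u=2\tau\log|z|^2+q+p$.

Fix $\delta>0$. Choose $r_1<1$ so that the ball $\{|z|\leq r_1\}$ in $X_0$ avoids $Z$, and so that on this ball
\[
|q+p-q(x)|\leq\delta,\qquad\tau\log r_1^2+q(x)<\Phi .
\]
Choose $\sigma\in(\tau,2\tau)$ with $(2\tau-\sigma)(1+|\log r_1^2|)\leq\delta$, and put
\[
l=\sigma\log|z|^2+q(x)-3\delta .
\]
On $X_0$ we have $l<\Phi$ for $|z|\leq r_1$. For a small enough $r_2<r_1$ we also have
\begin{equation}\label{eq: spheres}
l<\Phi+u\ \text{ on }\{|z|=r_1\},\qquad l>\Phi+u\ \text{ on }\{|z|=r_2\}.
\end{equation}

Approximate $u$ from above by smooth $\bb$-psh functions on $S$. By Dini's theorem the convergence is uniform on the two spheres. After scaling and subtracting small constants, we get a smooth, negative, strictly $\bb$-psh function on $S$ that still satisfies \eqref{eq: spheres}. Lemma~\ref{lem: hypersurface} extends it to a continuous $\bb$-psh function $\tilde u\leq0$ on the part of $Y$ over a smaller disc.

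For small $t\neq0$, the inequalities \eqref{eq: spheres} for $\tilde u$, and the inequality $l<\Phi$, hold on $Y_t$. Hence
\[
v_t=\begin{cases}l-\Phi&\text{on }\{|z|\leq r_2\},\\ \max(l-\Phi,\tilde u)&\text{on }\{r_2\leq|z|\leq r_1\},\\ \tilde u&\text{elsewhere}\end{cases}
\]
is a nonpositive $\bb$-psh function on $Y_t$. By Lemma~\ref{lem: lower},
\[
W^*(t,0)\geq\Big(1-\frac{n\ka}\sigma\Big)\Phi(t,0)+\frac{n\ka}\sigma\big(q(x)-3\delta\big).
\]
Insert this in \eqref{eq: definition}, and let $t\to0$ using the upper semicontinuity of $\W\vp$. Then let $\delta\to0$, so that $\sigma\to2\tau$.
\end{proof}

\subsection{Extending the Wronskian by approximation}

\begin{proof}[Proof of Theorem~\ref{thm: Wronskian}]
Take continuous functions $f_k>\vp$ decreasing to $\vp$, and discs $\Delta_k\Subset\Delta$ containing $0$ and increasing to $\Delta$. Apply Lemma~\ref{lem: regularization} over $\Delta_k$ with $f=f_k$, $\delta=1/k$ and the hypersurface $X_0$. We get functions $\vp_k$ and $\rho_k$ such that $\vp_{k,i}=\vp_k+\rho_k/i$ has a K\"ahler model with respect to $\te+\om/k$ for every $i\geq1$. Define
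\[
\W\vp=\ls_{k}\ \ls_{i}\ \W\vp_{k,i}.
\]
We have $\vp_{k,i}\leq f_l$ for $k\geq l$. So property (a) for $\vp_{k,i}$ gives local uniform upper bounds, and the definition makes sense. More precisely, take a chart as in (a), and let $l$ be large and $k\geq l$. Near $x$, the function $\W\vp_{k,i}$ is bounded by the right hand side of (a), computed with $f_l$ on the translated ball, plus $O(1/l)$. This bound is continuous in the center, so it holds for $\W\vp$. Letting $l\to\infty$ proves (a).

For (b), fix a compactly supported function $\Lambda\leq0$ on $\C^n$ which is smooth away from $0$, equals $\log|\zeta|^2-C_n$ near $0$, and satisfies $dd^c\Lambda\geq-\frac12dd^c|\zeta|^2$. To get one, cut off $\log|\zeta|^2$ and dilate. Let $(Y',\bb')$ be the K\"ahler model of $g$. By compactness there is $r_0>0$ such that each point of $Y'$ is the center of a coordinate ball $\{|z|<r_0\}$ on which $\bb'\geq\frac12dd^c|z|^2$, with $\bb'=dd^c|z|^2$ at the center. Choose $\ka_0$ so that, for $\ka\leq\ka_0$, the function
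\[
u(z)=2\tau\,\Lambda\big(z/\sqrt{2\tau}\big)
\]
has compact support in this ball. Extended by zero, it is a nonpositive $\bb'$-psh function on $Y'$.

Let $x\in X_0$ lie outside $Z(g)$, outside all the sets $\{\vp_k=-\infty\}$, and outside the analytic set in the hypothesis on $\psi$. Almost every point has these properties. Take $z$ and $u$ centered at $x$, and extend $z$ to a fibered chart near $x$. Then $J(x)\leq1/c$. The function
\[
v=g+u+\psi+\rho_k/i
\]
is $(\te+\om/k)$-psh on $X_0$, and $v\leq\vp_{k,i}$. Near $x$ it has the form $2\tau\log|z|^2+q$ with $q$ continuous and
\[
q(x)=(g+\psi+\rho_k/i)(x)-2\tau\big(\log(2\tau)+C_n\big).
\]
Moreover $\vp_{k,i}(x)\geq(g+\psi+\rho_k/i)(x)$. By Lemma~\ref{lem: central fiber},
\[
\W\vp_{k,i}(x)\geq(g+\psi+\rho_k/i)(x)-n\ka\big(\log(2\tau)+C_n\big)+\ka\log(\ka^nc).
\]
Since $\tau=(n+1)\ka$, the terms containing $\log\ka$ cancel. Letting $i\to\infty$ and then $k\to\infty$, we obtain (b) almost everywhere on $X_0$, and hence everywhere on $X_0$.
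\end{proof}

We will use (a) in the following form.

\begin{cor}\label{cor: Taylor}
Let $Q$ be a compact subset of an open set $O\subset X_t$. Let $h\in C^\infty(O)$, and let $\gamma$ be a K\"ahler form on $O$ with $\te|_O+dd^ch\leq\gamma$. There is $\ka_1>0$ such that, for every $\ka\leq\ka_1$, every $M\in\R$, and every $\vp$ as in Theorem~\ref{thm: Wronskian} with $\vp\leq h+M$ on $O$,
\[
\W\vp\leq h+M+\ka\log\frac{\gamma^n}{\om^n}+C_n\ka\qquad\text{on }Q .
\]
The constant $\ka_1$ is uniform as $\te$ ranges over a bounded set in a finite dimensional space of closed forms. If $Q=O=X_t$, $h=0$, and $\gamma$ is a fixed multiple of $\om$, it is also uniform in $t$.
\end{cor}

\begin{proof}
Cover $Q$ by finitely many fibered charts with potentials $p$ for $\te$. Given $x\in Q$, make an affine change of $z$ so that $x=(t,0)$ and $\gamma(x)=\ka\,dd^c|z|^2$. The new unit ball has diameter $O(\sqrt\ka)$, and $\ka^n/J(x)=(\gamma^n/\om^n)(x)$. Subtract from $p$ the real part of a holomorphic polynomial in $z$ of degree at most two, so that $p(x)=0$ and
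\[
h+p\leq h(x)+\ka|z|^2+O(\ka^{3/2})\qquad\text{on }\{t\}\times\overline\B .
\]
For small $\ka$ the right hand side is at most $h(x)+2\ka$, and we apply Theorem~\ref{thm: Wronskian}(a). The error terms depend only on bounds for $\gamma^{\pm1}$ and for the third derivatives of $h+p$ in the original charts. This gives the uniformity statements.
\end{proof}

\section{Barriers in big classes}\label{sec: barriers}

In this section $(X,\om)$ is a compact K\"ahler manifold of dimension $n$ with $\int_X\om^n=1$, and $\{\te\}$ is big. We solve all equations on K\"ahler models, so no regularity theory in big classes is needed.

\begin{lem}\label{lem: lower barrier}
If $0<c<\Vol(\te)$, there is $g\in\PSH(X,\te)$ with a K\"ahler model such that $\sup_Xg=0$ and $\te_g^n\geq c\,\om^n$ outside $Z(g)$.
\end{lem}

\begin{proof}
By (V2), $\Vol(\te-\delta\om)>c$ for some $\delta>0$. Apply Lemma~\ref{lem: regularization} to the form $\te-\delta\om$ and the function $V_{\te-\delta\om}$. Then $\vp'+\rho\in\PSH(X,\te)$ has a K\"ahler model $(Y,\bb)$. By (V1), $\int_Y\bb^n$ is at least the mass of $V_{\te-\delta\om}+\rho$, which is at least $\Vol(\te-\delta\om)>c$.

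By Yau's theorem there is $u\in C^\infty(Y)$ with $\bb_u>0$ and $\bb_u^n=c\,\mu^*\om^n+c'\bb^n$, where $c'>0$ is determined by the total mass. Take $g=\vp'+\rho+u$, normalized by a constant.
\end{proof}

For the upper barrier we regularize the average of $V_\te$ and a K\"ahler current, as in \cite[Section 4]{G24}, and then extrapolate.

\begin{lem}\label{lem: upper barrier}
Suppose that $\Vol(\te)\leq V$, and that $\sup_Xu\leq\int_Xu\,\om^n+C_0$ for all $u\in\PSH(X,\te)$. Then there are a Zariski open set $O\subset X$, a compact set $Q\subset O$, a function $h\in C^\infty(O)$, and a K\"ahler form $\gamma$ on $O$ such that:
\begin{enumerate}
\item $\te_h\leq\gamma$ on $O$, and $\gamma^n\leq2^{n+1}Ve^h\om^n$ on $Q$;
\item every $u\in\PSH(X,\te)$ satisfies $\ \sup_Xu-2C_0\leq\sup_O(u-h)=\sup_Q(u-h)$.
\end{enumerate}
\end{lem}

\begin{proof}
For small $\delta>0$, Lemma~\ref{lem: lower barrier} gives $v_0\in\PSH(X,\te-3\delta\om)$ with a K\"ahler model and $v_0\leq0$. Put $O=X\setminus Z(v_0)$. Apply Lemma~\ref{lem: regularization} to the $(\te-\delta\om)$-psh function $\frac12(v_0+V_\te)$. We get
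\[
\vp'\geq\tfrac12(v_0+V_\te)\geq v_0
\]
and a $\delta\om$-psh function $\rho$, both smooth on $O$, such that $\vp'+\rho\in\PSH(X,\te)$ has a K\"ahler model $(Y,\bb)$. Choose $\eta>0$ with $\eta\te\leq\delta\om$. Then
\[
v=(1+\eta)v_0+2\rho+\text{constant}
\]
is $\te$-psh and smooth on $O$. We fix the constant by $\sup_Xv=0$.

Define $f$ on $Y$ by $f\bb^n=e^{2(\vp'+\rho)}\mu^*\om^n$. It is continuous, and it is positive over $O$. For $\nu\in(0,1]$ choose a smooth $f_\nu>0$ with $f\leq f_\nu\leq f+\nu$. By the Aubin--Yau theorem there is a smooth $u_\nu$ with
\[
\bb_{u_\nu}>0,\qquad\bb_{u_\nu}^n=Ve^{2u_\nu}f_\nu\,\bb^n .
\]
At a minimum point of $u_\nu$ we have $1\leq Ve^{2u_\nu}(\sup f+1)$, so $u_\nu$ is bounded below independently of $\nu$. On $O$ put
\[
h=2(\vp'+\rho+u_\nu)-v,\qquad\gamma=2\bb_{u_\nu}.
\]
Then $\te_h=\gamma-\te_v\leq\gamma$. Also $h\geq V_\te-\eta v_0-C'$, with $C'$ independent of $\nu$. So we can choose a compact set $Q=\{v_0\geq-R\}$, independent of $\nu$, such that $h\geq V_\te+2C_0+1$ on $O\setminus Q$. Now fix $\nu\leq\min_Qf$. Then $f_\nu\leq2f$ on $Q$, and since $v\leq0$ we get (1).

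Integrating the equation gives
\[
V\int_Xe^{2(\vp'+\rho+u_\nu)}\om^n\leq\int_Y\bb^n\leq V .
\]
By Jensen's inequality, $\int_Xh\,\om^n\leq-\int_Xv\,\om^n\leq C_0$. Hence, for $u\in\PSH(X,\te)$,
\[
\sup_O(u-h)\geq\int_X(u-h)\,\om^n\geq\sup_Xu-2C_0 .
\]
On $O\setminus Q$ we have $u-h\leq\sup_Xu+V_\te-h\leq\sup_Xu-2C_0-1$. This proves (2).
\end{proof}

\section{Extension of potentials and a consequence}\label{sec: iteration}

In this section $\alpha$ is a smooth closed semipositive $(1,1)$-form on $\X$, and $\te=\chi+\alpha$. We fix a constant $B>1$ with
\[
-(B-1)\om\leq\te\leq(B-1)\om .
\]
The metrics $\om|_{X_t}$ form a smooth family over $\overline\Delta$, so their Green functions have a uniform lower bound. Hence there is $C_0$, depending only on $(\X,\om)$ and $B$, such that $\sup_{X_t}u\leq\int_{X_t}u\,\om^n+C_0$ for all $t$ and all $u\in\PSH(X_t,B\om)$.

\begin{thm}\label{thm: extension}
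Let $g,\psi\in\PSH(X_0,\te)$ be nonpositive. Suppose that $g$ has a K\"ahler model and $\te_g^n\geq c\,\om^n$ outside $Z(g)$, with $c>0$. Suppose that $\psi$ is finite and continuous outside a proper analytic subset. For every $a\in(0,1]$ there is $U\in\PSH(\X,\te)$ such that:
\begin{enumerate}
\item $U\geq ag+(1-a)\psi+\log(a^nc)-C_n$ on $X_0$;
\item if $V$ is a constant with $\Vol(\te|_{X_t})<V$ for all $t\in\Delta$, then $U\leq\log V+2C_0+C_n$ on $\X$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $\Psi=ag+(1-a)\psi\leq0$. For small $\ka>0$ let
\[
\la_j=(1+\ka)^{-j},\qquad\te^j=\te+\la_jB\om=(1-\la_j)\te+\la_j\te^0 .
\]
Note that $\te^0\geq\om$. Starting from $\vp_0=0\in\PSH(\X,\te^0)$, define
\[
\vp_{j+1}=\frac{\W\vp_j}{1+\ka},
\]
where Theorem~\ref{thm: Wronskian} is applied with the form $\te^j$. Since $\alpha\geq0$, we have $\te^j+\ka\chi\leq\te^j+\ka\te=(1+\ka)\te^{j+1}$. So $\vp_{j+1}$ is $\te^{j+1}$-psh, provided it is not identically $-\infty$. The first step shows that $\vp_{j+1}|_{X_0}\not\equiv-\infty$, so the recursion can be continued.

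\emph{Step 1: the lower bound on $X_0$.} Let $\ka\leq\min\big(\ka_0(\frac12\te^0,0),\ka_0(\frac a2\te,\frac a2g)\big)$. We prove by induction that
\begin{equation}\label{eq: induction}
\vp_j\geq(1-\la_j)\Psi+d_j\qquad\text{on }X_0
\end{equation}
for suitable constants $d_j$, starting with $d_0=0$. We apply Theorem~\ref{thm: Wronskian}(b) to the right hand side of \eqref{eq: induction}, splitting it in one of two ways.

If $\la_j\geq\frac12$, we take the function $0$ with the K\"ahler form $\te'=\frac12\te^0$. The remainder is psh with respect to $\te''=(1-\la_j)\te+(\la_j-\frac12)\te^0$. The density of $(\te')^n$ is at least $c_j:=2^{-n}$.

If $\la_j<\frac12$, we take the function $\frac a2g$ with $\te'=\frac a2\te$. The remainder
\[
(\tfrac12-\la_j)ag+(1-\la_j)(1-a)\psi+d_j
\]
is psh with respect to $\te''=(1-\la_j-\frac a2)\te+\la_j\te^0$. The density is at least $c_j:=(a/2)^nc$.

In both cases, using $\Psi\leq0$, we get
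\[
\W\vp_j\geq(1-\la_j+\ka)\Psi+d_j+\ka(\log c_j-C_n)\qquad\text{on }X_0 .
\]
Dividing by $1+\ka$ gives \eqref{eq: induction} for $j+1$, with $d_{j+1}=\big(d_j+\ka(\log c_j-C_n)\big)/(1+\ka)$. The second case occurs for all large $j$, so
\[
\lim_{j\to\infty}d_j=\log\big((a/2)^nc\big)-C_n .
\]

\emph{Step 2: passing to the limit.} We have $\te^j\leq2B\om$. Apply Corollary~\ref{cor: Taylor} on every fiber with $h=0$ and $\gamma=2B\om$. For all small $\ka$ and all $j$ it gives
\[
(1+\ka)\sup_{\X}\vp_{j+1}\leq\sup_{\X}\vp_j+\ka\big(n\log(2B)+C_n\big).
\]
Hence $\vp_j\leq n\log(2B)+C_n$, independently of $j$ and $\ka$. Write $\vp_j^{(k)}$ for the sequence obtained with $\ka=1/k$, and set
\[
U=\ls_k\ \ls_j\ \vp_j^{(k)} .
\]
By Step 1 this function satisfies (1). In particular it belongs to $\PSH(\X,\te)$.

\emph{Step 3: the upper bound.} Fix $t\in\Delta$. We claim that, for all $\ka$ below a threshold that may depend on $t$,
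\begin{equation}\label{eq: fiber bound}
\limsup_{j\to\infty}\ \sup_{X_t}\vp_j\leq\log V+2C_0+C_n .
\end{equation}
By (V2) there is $b\in(0,1]$ with $\Vol((\te+b\om)|_{X_t})\leq V$. Consider only those $j$ with $\la_jB<b$. If $\te+b\om$ is not big on $X_t$, then $\vp_j\equiv-\infty$ on $X_t$ and the claim is trivial.

Otherwise, apply Lemma~\ref{lem: upper barrier} on $X_t$ to $\te+b\om\leq B\om$. We get $O,Q,h,\gamma$, which do not depend on $\ka$ or $j$, and $\te^j+dd^ch\leq\gamma$ on $O$. Put
\[
M_j=\sup_O(\vp_j-h)=\sup_Q(\vp_j-h)\in[-\infty,\infty).
\]
For small $\ka$, Corollary~\ref{cor: Taylor} gives
\[
(1+\ka)\vp_{j+1}\leq h+M_j+\ka(h+\log V+C_n)\qquad\text{on }Q .
\]
Thus $(1+\ka)M_{j+1}\leq M_j+\ka(\log V+C_n)$, and $\limsup_jM_j\leq\log V+C_n$. Since $\sup_{X_t}\vp_j\leq M_j+2C_0$, this proves \eqref{eq: fiber bound}.

By \eqref{eq: fiber bound}, we have $\limsup_k\limsup_j\vp_j^{(k)}\leq\log V+2C_0+C_n$ at every point of $\X$. The left hand side equals $U$ almost everywhere, which proves (2).
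\end{proof}

Part (1) alone gives the invariance of volumes.

\begin{proof}[Proof of Theorem~\ref{thm: volume}]
The fiber $X_0$ plays no special role, so by symmetry it suffices to show that $\Vol(\te|_{X_t})\geq\Vol(\te|_{X_0})$ for every $t$. We may assume that $\te|_{X_0}$ is big. Let $0<c<\Vol(\te|_{X_0})$, and take $g$ from Lemma~\ref{lem: lower barrier}. Theorem~\ref{thm: extension} with $a=1$ and $\psi=g$ gives $U\in\PSH(\X,\te)$ with $U\geq g-O(1)$ on $X_0$.

Fix $\delta>0$ and a disc $\Delta'\Subset\Delta$ containing $0$. By Lemma~\ref{lem: regularization}, over $\Delta'$ there are $U'\geq U$ and $\rho$ such that $U'+\rho$ has a K\"ahler model $(Y,\bb)$ with respect to $\te+\delta\om$, and the strict transform $S$ of $X_0$ is smooth. The mass of $(U'+\rho)|_{X_0}$ is $\int_S\bb^n$. By (V1) it is at least the mass of $g+\rho|_{X_0}$, which is at least $c$.

As cycles, all fibers of $Y\to\Delta'$ are homologous, and the fiber over $0$ is the sum of $S$ and an effective divisor. Hence, for $t$ outside a discrete subset of $\Delta'$,
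\[
\Vol((\te+\delta\om)|_{X_t})\geq\int_{Y_t}\bb^n\geq\int_S\bb^n\geq c .
\]
By (V3), $\Vol((\te+\delta\om)|_{X_t})\geq c$ for every $t\in\Delta'$. Let $\delta\to0$ using (V2). Then let $\Delta'$ increase to $\Delta$ and $c$ increase to $\Vol(\te|_{X_0})$.
\end{proof}

\section{Invariance of plurigenera}\label{sec: plurigenera}

It remains to remove the K\"ahler perturbation. The volumes may tend to zero in this limit, but they cancel between the two estimates of Theorem~\ref{thm: extension}. As in Demailly--Peternell \cite{DPe03}, the potential that supplies the volume is given a small fixed weight, so that it does not affect integrability.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $h_L$ be the metric on $L$, let $m\alpha\geq0$ be its curvature form, and put $\te=\chi+\alpha$. Choose $B$ so that the inequalities at the start of Section~\ref{sec: iteration} hold for all the forms $\te+\ee\om$ with $0\leq\ee\leq1$.

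Let $s\in H^0(X_0,mK_{X_0}+L)$ be nonzero. Measure it with $h_L$ and the metric $J^{-1}$ on the canonical bundle, and scale it so that $|s|\leq1$. Then
\[
\psi=\tfrac1m\log|s|^2\leq0
\]
is $\te$-psh on $X_0$ and smooth outside the zero set of $s$. By Skoda's integrability theorem, we can fix $a\in(0,1]$ such that $e^{-(m-1)au}$ is integrable for every $u\in\PSH(X_0,B\om)$.

For $\ee\in(0,1]$ the class of $\te+\ee\om$ is big on $X_0$. By Theorem~\ref{thm: volume}, its volume $v_\ee>0$ is the same on all fibers. Lemma~\ref{lem: lower barrier} with $c=v_\ee/2$ gives $g_\ee\in\PSH(X_0,\te+\ee\om)$ with $\sup_{X_0}g_\ee=0$. Apply Theorem~\ref{thm: extension} to $\te+\ee\om$, $g_\ee$ and $\psi$, with $V=2v_\ee$, and subtract $\log v_\ee$ from the result. We obtain $U_\ee\in\PSH(\X,\te+\ee\om)$ such that
\[
U_\ee\leq C\ \text{ on }\X,\qquad U_\ee\geq ag_\ee+(1-a)\psi-C\ \text{ on }X_0,
\]
with $C$ independent of $\ee$.

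Choose $\ee_k\to0$ such that $g_{\ee_k}$ converges almost everywhere on $X_0$ to some $g\in\PSH(X_0,B\om)$. Then $U=\ls_kU_{\ee_k}$ is $\te$-psh on $\X$, and
\[
U\geq ag+(1-a)\psi-C\geq ag+\psi-C
\]
almost everywhere on $X_0$. The singular metric $J^{-(m-1)}h_Le^{-(m-1)U}$ on $(m-1)K_{\X}+L$ has curvature $(m-1)\te_U+\alpha\geq0$. Moreover,
\[
\int_{X_0}|s|^2e^{-(m-1)U}\om^n\leq e^{(m-1)C}\int_{X_0}e^{\psi}e^{-(m-1)ag}\,\om^n<\infty .
\]
By Theorem~\ref{thm: OT}, $s$ extends to a section of $mK_{\X}+L$.

We have worked over a smaller disc, so for the original family this shows that every section on a fiber extends to a neighborhood of that fiber. The sheaf $\pi_*(mK_{\X}+L)$ is coherent and $\Delta$ is Stein, so by Cartan's theorem B the extension can be chosen on all of $\X$. Finally, the extensions of a basis of $H^0(X_t,mK_{X_t}+L)$ remain linearly independent on nearby fibers. Thus $h^0(X_t,mK_{X_t}+L)$ is lower semicontinuous in $t$. It is upper semicontinuous by Grauert's theorem, and hence it is constant.
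\end{proof}

\begin{thebibliography}{BEGZ10}

\bibitem[Aub78]{Aub78} T. Aubin, \emph{\'Equations du type Monge--Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. 102 (1978), 63--95.

\bibitem[BB10]{BB10} R. Berman and S. Boucksom, \emph{Growth of balls of holomorphic sections and energy at equilibrium}, Invent. Math. 181 (2010), 337--394.

\bibitem[BK07]{BK07} Z. B\l ocki and S. Ko\l odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007), 2089--2093.

\bibitem[Bou02]{Bou02} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. 13 (2002), 1043--1063.

\bibitem[BEGZ10]{BEGZ10} S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Monge--Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010), 199--262.

\bibitem[Cao17]{Cao17} J. Cao, \emph{Ohsawa--Takegoshi extension theorem for compact K\"ahler manifolds and applications}, in Complex and Symplectic Geometry, Springer INdAM Ser. 21, 2017, 19--38.

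\bibitem[CP20]{CP20} J. Cao and M. P\u{a}un, \emph{On extension of pluricanonical forms defined on the central fiber of a K\"ahler family}, arXiv preprint, 2020.

\bibitem[CGZ13]{CGZ13} D. Coman, V. Guedj and A. Zeriahi, \emph{Extension of plurisubharmonic functions with growth control}, J. Reine Angew. Math. 676 (2013), 33--49.

\bibitem[Dem92]{Dem92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992), 361--409.

\bibitem[DP04]{DP04} J.-P. Demailly and M. P\u{a}un, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004), 1247--1274.

\bibitem[DPe03]{DPe03} J.-P. Demailly and T. Peternell, \emph{A Kawamata--Viehweg vanishing theorem on compact K\"ahler manifolds}, J. Differential Geom. 63 (2003), 231--277.

\bibitem[GL10]{GL10} B. Guan and Q. Li, \emph{Complex Monge--Amp\`ere equations and totally real submanifolds}, Adv. Math. 225 (2010), 1185--1223.

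\bibitem[GZ17]{GZ17} V. Guedj and A. Zeriahi, \emph{Degenerate complex Monge--Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.

\bibitem[Gup24]{G24} P. Gupta, \emph{Complete geodesic metrics in big classes}, arXiv preprint, January 2024.

\bibitem[HLR26]{HLR26} C. D. Hacon, Y. Li and S. Rao, \emph{On pseudo-effectivity and volumes of adjoint classes in K\"ahler families with projective central fiber}, arXiv:2602.04158.

\bibitem[Kis78]{Kis78} C. O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. 49 (1978), 137--148.

\bibitem[Lev83]{Lev83} M. Levine, \emph{Pluri-canonical divisors on K\"ahler manifolds}, Invent. Math. 74 (1983), 293--303.

\bibitem[LLR26]{LLR26} M.-L. Li, X.-L. Liu and S. Rao, \emph{Deformation invariance of canonical nefness in smooth K\"ahler morphisms}, arXiv:2609.14435.

\bibitem[P\u{a}u07]{Pau07} M. P\u{a}un, \emph{Siu's invariance of plurigenera: a one-tower proof}, J. Differential Geom. 76 (2007), 485--493.

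\bibitem[P\u{a}u17]{Pau17} M. P\u{a}un, \emph{Relative adjoint transcendental classes and Albanese map of compact K\"ahler manifolds with nef Ricci curvature}, Adv. Stud. Pure Math. 74 (2017), 335--356.

\bibitem[Sch12]{Sch12} G. Schumacher, \emph{Positivity of relative canonical bundles and applications}, Invent. Math. 190 (2012), 1--56.

\bibitem[Siu98]{Siu98} Y.-T. Siu, \emph{Invariance of plurigenera}, Invent. Math. 134 (1998), 661--673.

\bibitem[Siu02]{Siu02} Y.-T. Siu, \emph{Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type}, in Complex Geometry (G\"ottingen, 2000), Springer, 2002, 223--277.

\bibitem[Tsu10]{Tsu10} H. Tsuji, \emph{Dynamical construction of K\"ahler--Einstein metrics}, Nagoya Math. J. 199 (2010), 107--122.

\bibitem[Yau78]{Yau78} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978), 339--411.

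\end{thebibliography}

\end{document}
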